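# Toroidal models of wild covers: Kato's question and Jung's method

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato asked whether a finite étale cover of the complement of a normal crossings divisor always extends, after a modification of the base, to a finite morphism of log regular schemes. We show that the answer is no, in every positive residue characteristic and every dimension at least two. We then show that the answer is yes for every Galois cover of an excellent surface. Finally, for an arbitrary finite cover of a regular excellent surface, finitely many point blow-ups of the base leave only toric singularities on the normalized cover. Thus Jung's method works in all characteristics.

## 1. Introduction

Let $X$ be a regular integral excellent scheme with function field $K$. Let $L/K$ be a finite extension, and let $Y$ be the normalization of $X$ in $L$. Call a pair $(X,D)$ *toroidal* if the functions invertible outside $D$ form a log regular structure in the sense of [Ka], with boundary $D$. We take the following formulation from [Wa1, 3.5–3.6].

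**Question (Kato [Ka, 12.4.1]).** Suppose $Y\to X$ is étale outside a strict normal crossings (snc) divisor $D$. Is there a proper birational morphism $X_0\to X$, an isomorphism outside $D$, such that $X_0$ and its normalization in $L$ are both toroidal for the inverse images of $D$?

Waeterschoot [Wa1] proves balancing, harmonicity and Riemann–Hurwitz theorems for covers of skeleta, assuming that a finite morphism of toroidal models is given. He records Kato's question as wide open.

For surfaces, a weaker question asks only for a regular $X_0$ whose normalization has toric singularities. This is the reduction step in Jung's method of resolution.

### Previous results

* For tame covers, both questions have positive answers by Abhyankar's lemma. For wild covers it is not enough to make the branch locus snc [Ab1].
* Abhyankar settled cyclic covers of degree $p$ in dimension two; see [Ab3] and [Ka, §12.4].
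* Piltant [Pi] answered the weaker question locally along a valuation, when the extension of valuation rings is defectless or has degree $p$.
* Defectless extensions in dimension two can be locally monomialized [CP, Cu2]. This can fail in the presence of defect [Cu1]. The counterexample in [Cu1] does not decide Kato's question, since it has a cofinal sequence of quasi-finite extensions of regular local rings.

### New results

**Theorem A.** *Let $R$ be a two-dimensional excellent regular local ring with fraction field $K$, residue characteristic $p>0$ and regular parameters $u,v$. Put $q=p^2$ and assume $p\in u^qR$, which is automatic in characteristic $p$. Let $L=K(s,y)$, where*
$$s^{q+1}=u,\qquad y^{p^3}+y^{p^2}-y=s^{-p}-v\,s^{-q}.$$
*Then $[L:K]=p^3(p^2+1)$, and the normalization of $R$ in $L$ is étale outside $u=0$.*

*There is no proper birational morphism $X_0\to\operatorname{Spec}R$ with a closed set $D_0\supset\{u=0\}$ such that $(X_0,D_0)$ is toroidal and the normalization of $X_0$ in $L$ is toroidal for the inverse image of $D_0$.*

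So Kato's question has a negative answer, even if one may enlarge the boundary. Over any field of characteristic $p$, a counterexample is the finite étale map
$$\mathbb G_m\times\mathbb A^1\longrightarrow \mathbb G_m\times\mathbb A^1\subset\mathbb A^2,\qquad (s,y)\longmapsto\bigl(s^{q+1},\ s^{q-p}-s^q(y^{p^3}+y^{p^2}-y)\bigr).$$
Its product with $\mathbb A^{n-2}$ is a counterexample in dimension $n$: apply the theorem at the generic point of $u=v=0$.

For an arithmetic example, let $\mathcal O$ be any excellent discrete valuation ring (DVR) with residue characteristic $p$ and uniformizer $\varpi$. The theorem applies to
$$R=\bigl(\mathcal O[u,v]/(u^q(1+v)-\varpi)\bigr)_{(u,v)},\tag{1}$$
which is a local ring on a model of the projective line.

By a *surface* we mean an integral separated Noetherian excellent scheme of dimension two. There are no assumptions on its residue fields.

**Theorem B.** *Let $X$ be a regular surface, $D$ an snc divisor, and $L/K$ a finite Galois extension such that $Y\to X$ is étale outside $D$. There is a finite sequence of blow-ups $X_0\to X$ at closed points over $D$ such that the normalization of $X_0$ in $L$ is toroidal for the inverse image of $D$.*

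**Theorem C.** *Let $X$ be a regular surface and $L/K$ any finite extension, possibly inseparable. There is a finite sequence of blow-ups $X_0\to X$ at closed points such that the normalization of $X_0$ in $L$ has only toric singularities.*

In both cases we prove that the obvious algorithm terminates: blow up the points over which the conclusion fails, and repeat.

**Corollary D.** *Let $k$ be a complete discretely valued field and $C'\to C$ a finite, generically Galois morphism of smooth proper connected $k$-curves. Every proper model of $C$ is dominated by an snc model whose normalization in $C'$ is toroidal. Here the boundary is the special fibre together with the closure of the branch locus, and its inverse image upstairs.*

*If the residue characteristic is positive, this conclusion fails for some separable non-Galois cover of $\mathbb P^1_k$.*

The first statement follows from resolution of surfaces and Theorem B. The second follows from Theorem A and (1). Thus the toroidal covers assumed in [Wa1] exist for all Galois covers of curves. This includes base change along any finite Galois extension of $k$; compare [Wa2].

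We do not settle Kato's question for Galois covers in dimension three or more.

**Sources of the method.** Self-reproducing sequences of blow-ups were used in [CP, Cu1]. The degree formula (4) below, and the construction of a toric ring underneath a regular one, appear for regular rings in [CP, §7] and [Cu2, §3.1]. The parameter $t$ in §5 is a version of the skewness of [FJ].

## 2. Standard facts

A local ring $T$ of $L$ *lies over* a normal local ring $A$ of $K$ if it is the localization, at a maximal ideal, of the integral closure of $A$ in $L$. If a valuation ring $V$ dominates $A$, each such maximal ideal is the centre of an extension of $V$. We use the same letter for a valuation and its ring.

**(F1) Quadratic sequences** [Ab2, Theorems 1 and 3, Lemma 12]. Let $R$ be a two-dimensional regular local ring. The unions of infinite sequences of quadratic transforms of $R$ are exactly the valuation rings $V$ of its fraction field that dominate $R$ with algebraic residue extension. They have rational rank one or two. Every two-dimensional regular local ring containing $R$ and dominated by $V$ belongs to the sequence.

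**(F2) Resolution.** Surfaces have resolutions [Li], and curves on regular surfaces have embedded resolutions. In particular, if $R$ is excellent, each nonzero $g\in V$ is a unit times a monomial in regular parameters in every sufficiently late ring of the sequence.

**(F3) Toroidal rings** [Ka, §§4, 8, 10, 11], [Ni, §§4–5]. A two-dimensional toroidal local ring $A$ with nonempty boundary is of one of two types.

* Its characteristic monoid has rank one. Then $A$ is regular and the boundary is one regular curve.
* Its characteristic monoid has rank two. Then the boundary has two components.

The ring is regular exactly when this monoid is free. We call a local ring *toric* if it is toroidal for some boundary.

Suppose $Q\to A$ is a chart by the characteristic monoid, and $Q\subset Q'\subset Q^{\rm gp}$ with $Q'$ finitely generated and saturated. Then $A\otimes_{\mathbb Z[Q]}\mathbb Z[Q']$ is the subring $A[Q']$ of the fraction field. It is normal, and it is toroidal with chart $Q'$ for the inverse image of the boundary.

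**(F4) Zariski's main theorem.** Let $T$ be a normal local ring of $L$ that dominates $A$ and is essentially of finite type over it. If the residue extension is algebraic and $\mathfrak m_AT$ is $\mathfrak m_T$-primary, then $T$ lies over $A$.

## 3. Proof of Theorem A

Write $P(Y)=Y^{p^3}+Y^{p^2}-Y$ and $K'=K(s)$. Then $[K':K]=q+1$ and $[L:K']\le p^3$.

### Step 1. The valuation

Define elements of $K'$ by the Hénon recursion
$$x_0=1/s,\qquad x_1=v/s^q,\qquad x_{j+2}=x_j-x_{j+1}^q.$$
Put
$$u_j=x_j^{-q-1},\qquad v_j=x_{j+1}/x_j^q,\qquad w_j=u_j/v_j,\qquad z_j=v_j^q/u_j^{q-1}.$$
Then $(u_0,v_0)=(u,v)$, and substitution gives
$$u_j=z_jw_j^q,\qquad v_j=z_jw_j^{q-1},\qquad u_{j+1}=w_j/z_j,\qquad v_{j+1}=z_j^{-1}-1 .$$

Start with $R_0=R$. Given a regular local ring $R_j\subset K$ with parameters $u_j,v_j$, perform the $q$ quadratic transforms with successive parameters
$$(w_j,v_j),\quad (w_j,v_j/w_j),\quad\dots,\quad (w_j,v_j/w_j^{q-2}),\quad (w_j,z_j-1).$$
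The last ring, $R_{j+1}$, has parameters $u_{j+1},v_{j+1}$. In particular, all the denominators above are nonzero.

In each $R_j$, the element $u$ is a unit times a power of $u_j$. In each intermediate ring, the locus $u=0$ has two components.

Let $V=\bigcup R_j$. For nonzero $g\in V$, apply (F2) to $ug$ in a late intermediate ring. It follows that $g$ is a unit times a power of $u_j$ for large $j$. So $V$ has rational rank one. It is not discrete, since $V(u_j)=q^{-j}V(u)$.

### Step 2. The equation reproduces itself

Put $s_j=1/x_j$, so that $s_j^{q+1}=u_j$. The ring $R'_j=R_j[s_j]$ is regular with parameters $s_j,v_j$, and is the integral closure of $R_j$ in $K'$. Our hypothesis gives $p\in s_j^{q^2+q}R'_j$.

Let $B_j$ be the integral closure of $R_j$ in $L$, and put
$$c_j=x_j^p-x_{j+1}=s_j^{-q}(s_j^{q-p}-v_j).$$

**Claim.** *For each $j$ there is $y_j\in L$ with $P(y_j)-c_j\in B_j$.*

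Take $y_0=y$, and suppose $y_j$ is given. It is integral over $B_j[1/s_j]$, so it belongs to that ring. Let $\mu$ be the valuation of any minimal prime of $s_jB_j$, normalized by $\mu(s_j)=1$. Since $\mu(c_j)=-q$, we have
$$\mu(x_j)=-1,\qquad \mu(x_{j+1})=-q,\qquad \mu(y_j)=-1/p.\tag{2}$$
Give variables $X,X',Y$ the weights $1,q,1/p$. By (2) and the normality of $B_j$,
$$p\,\Phi(x_j,x_{j+1},y_j)\in s_jB_j\quad\text{for every }\Phi\in\mathbb Z[X,X',Y]\text{ of weighted degree}\le q^2.\tag{3}$$

Put $E=P(Y)-X^p+X'$. Modulo $p$,
$$\begin{aligned}P(X-Y^p-Y^q)&\equiv P(X)-(E+X^p-X')^p-(E+X^p-X')^q\\&\equiv X'^p-X+X'^q-E^p-E^q .\end{aligned}$$
Both sides have weighted degree at most $q^2$. Also $c_{j+1}=x_{j+1}^p-x_j+x_{j+1}^q$. By (3), the element
$$y_{j+1}=x_j-y_j^p-y_j^q$$
satisfies $P(y_{j+1})-c_{j+1}\in B_j\subset B_{j+1}$. This proves the claim.

### Step 3. No ring lying over $R_j$ is toroidal for $u=0$

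Keep $\mu$ as above and put $\zeta=s_jy_j^p$. Multiply the relation $P(y_j)-c_j\in B_j$ by $s_j^q$. In the residue field of $\mu$ we obtain
$$\bar\zeta^{\,q}=-\bar v_j .$$
Since $\bar v_j$ is a uniformizer of $R'_j/(s_j)$, the residue degree of $\mu$ over $K'$ is at least $p^2$. By (2), its ramification index is at least $p$.

Therefore $[L:K']=p^3$, the valuation $\mu$ is unique, its ramification index is $p$, and its residue degree is $p^2$.

Let $T$ lie over $R_j$, and suppose it is toroidal for $u=0$. This locus is irreducible. By (F3), it is defined by an element $\pi$ such that $T/(\pi)$ is a DVR.

Then $s_j$ is a unit times $\pi^p$, and $\pi y_j\in T$ by (2). So $\zeta$ is a unit times $(\pi y_j)^p$. Hence $\bar v_j$ is a unit times a $p^3$-th power in $T/(\pi)$. The extension of DVRs $R'_j/(s_j)\subset T/(\pi)$ therefore has ramification index at least $p^3$. This is impossible, because the extension of their fraction fields has degree $p^2$.

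### Step 4. Conclusion

By (3), $P'(y)\in-1+sB_0$ is a unit of $B_0$. By integrality, it is a unit in
$$R'_0[1/s][y]\cong R'_0[1/s][Y]/(P(Y)-c_0).$$
This ring is therefore finite étale over $R[1/u]$, and so equals $B_0[1/u]$.

Suppose now that a pair $(X_0,D_0)$ as in the theorem exists. Extend $V$ to a valuation $W$ of $L$. Let $A\subset T$ be the local rings at the centres of $V$ and $W$. They have dimension two, since $V$ is not discrete.

We reduce to the case where the boundary of $A$ has one component. If it has two, choose elements $g_1,g_2$ of a chart that vanish exactly on the first and on the second component. After taking powers, $V(g_1)=V(g_2)$. Put $g=g_1/g_2$.

Replace $A$ and $T$ by the normalizations of $A[g^{\pm1}]$ and $T[g^{\pm1}]$, localized at the centres of $V$ and $W$. By (F3), both remain toroidal for the inverse image of $D_0$, and $T$ still lies over $A$. Since $g$ has become a unit, the characteristic monoid of $A$ now has rank one.

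So $A$ is regular, and its boundary is the irreducible curve $u=0$. By (F1) and Step 1, $A=R_j$ for some $j$. This contradicts Step 3. ∎

## 4. Discs along a valuation

For the positive results, we interpolate between regular local rings by toric ones. The resulting chain is preserved by normalization in a finite extension.

Let $R$ be a two-dimensional excellent regular local ring with fraction field $K$, parameters $u,v$ and residue field $\kappa$. For a reduced fraction $\theta=c/e\in[0,1]$, put
$$A_\theta=R[u^iv^j:\ i\in\mathbb Z,\ j\ge0,\ i+j\theta\ge0],\qquad z=v^e/u^c.$$
By (F3), $A_\theta$ is normal. The radical $\mathfrak p$ of $(u)$ is generated by the monomials with $i+j\theta>0$. The quotient $A_\theta/\mathfrak p$ is $\kappa[z]$ if $\theta>0$, and $R/(u)$ if $\theta=0$.

Let $\xi_\theta$ be the valuation at $\mathfrak p$, normalized by $\xi_\theta(u)=1$. Let $\xi_\theta^+$ be its composite with the order of vanishing at $z=0$.

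Every nonzero $g\in R$ is a finite sum of distinct monomials $u^iv^j$ with unit coefficients, and $\xi_\theta(g)=\min(i+j\theta)$. This has two consequences.

* For $g\in K^\times$, the function $\theta\mapsto\xi_\theta(g)$ is continuous and piecewise affine.
* The value group of $\xi^+_\theta$ has basis $\xi_\theta^+(u),\xi^+_\theta(v)$. The coordinates $(i,j)$ of $\xi^+_\theta(g)$ satisfy $\xi_{\theta+\epsilon}(g)=i+j(\theta+\epsilon)$ for small $\epsilon\ge0$.

Now let $V$ be a valuation of $K$ of rational rank one that dominates $R$ with algebraic residue extension. Put
$$\tau=\min\{1,\ V(v)/V(u)\}.$$
For rational $\theta\in[0,\tau]$, let $R(\theta)$ be the localization of $A_\theta$ at the centre of $V$.

If $\theta<\tau$, the centre is the point $z=0$ of $\operatorname{Spec}(A_\theta/\mathfrak p)$. The ring $R(\theta)$ is then toric with residue field $\kappa$, and is regular only for $\theta=0$.

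If $\theta=\tau=c/e$, then either $\tau=1$ or $z$ is a unit of $V$. In both cases $\mathfrak pR(\tau)$ is generated by a monomial $u_1$, and $u$ is a unit times $u_1^e$. Thus $R_1=R(\tau)$ is regular, with $u_1$ as a regular parameter. Its residue field is generated over $\kappa$ by the residue of $z$. It contains $u/v$ or $v/u$, so $R_1\ne R$.

Choose a second parameter $v_1$ and repeat. Starting from $R_0=R$, we obtain a sequence $(R_i,u_i,v_i,\tau_i)$. By (F1), the $R_i$ belong to the quadratic sequence of $V$, and $\bigcup R_i=V$.

Each nonzero $g\in V$ is a unit times a power of $u_i$ in $R_i$, for all large $i$. Indeed, $g^k/u_0^l$ is a unit of $V$ for some $k>0$ and $l\ge0$, and $R_i$ is factorial.

**Definition.** The *discs* of $V$ are the rings $R_i(\theta)$ with $\theta\in[0,\tau_i)\cap\mathbb Q$. The valuation $\xi_\theta$ is the *boundary valuation* of the disc.

The discs are totally ordered by inclusion, and "late" refers to this order. The regular discs are exactly the $R_i$. In every disc, the locus $u_0=0$, with its reduced structure, is the spectrum of a DVR.

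The boundary valuation of a disc is negative on some element of every later disc. So a disc is determined by its boundary valuation.

Let $L/K$ be finite, and let $W$ be an extension of $V$ to $L$.

**Lemma 4.1.** *Let $T$ be a two-dimensional normal local ring of $L$, essentially of finite type over $R_0$ and dominated by $W$. Let $\mu_1,\dots,\mu_k$ be the valuations of the minimal primes of $u_0T$. Then $T$ dominates a disc of $V$ whose boundary valuation is equivalent to some $\mu_l|_K$. If $k=1$, then $T$ lies over this disc.*

*Proof.* If $T$ contained $V$, it would contain the integral closure of $V$ in $L$, and hence equal $W$. But a Noetherian valuation ring has dimension at most one. So there is a last $i$ with $R_i\subset T$. Put
$$\theta=\min_l\ \mu_l(v_i)/\mu_l(u_i).$$
By normality, $T$ contains $R_i(\theta')$ whenever $\theta'\le\min(\theta,\tau_i)$. The choice of $i$ forces $\theta<\tau_i$, so $T$ dominates the disc $R_i(\theta)$.

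If $l$ attains the minimum, then $\mu_l(u_i)>0$ and $\mu_l(z)=0$. The centre of $\mu_l$ on this disc is therefore $\mathfrak p$, which proves the first assertion.

If $k=1$, then $(u_i,z)T$ is $\mathfrak m_T$-primary, and (F4) applies. ∎

By (F2), $W$ dominates a two-dimensional regular local ring $S_0$ of $L$ that is essentially of finite type over $R_0$. Construct from it a sequence $(S_j,x_j,y_j)$ and the discs of $W$. After dropping initial terms, we may assume that $u_0$ is a unit times a power of $x_0$ in $S_0$.

**Proposition 4.2.** *Lying over is an order-preserving bijection between a final segment of the discs of $W$ and a final segment of the discs of $V$.*

*Proof.* By Lemma 4.1, each disc $S'$ of $W$ lies over a disc of $V$, necessarily $S'\cap K$. The boundary valuation of $S'$ restricts to that of $S'\cap K$. This defines an order-preserving injection.

Conversely, let $R'$ be a disc of $V$, and let $T$ be the ring lying over it at the centre of $W$. As $R'$ varies, the rings $T$ increase to $W$. So $T\supset S_0$ when $R'$ is late.

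Apply Lemma 4.1 to $S_0\subset T$ and the trivial extension $L/L$. We obtain a disc $S'$ of $W$ whose boundary valuation belongs to a minimal prime of $u_0T$. This valuation restricts to the boundary valuation of $R'$. Hence $S'\cap K=R'$, and $S'=T$. ∎

## 5. The Galois case along a valuation

Proposition 4.2 identifies two chains, each containing a sequence of regular rings. We must show that, in the Galois case, these two sequences meet.

**Theorem 5.1.** *In the setting of §4, suppose $L/K$ is Galois. There are arbitrarily large $i$ such that some $S_j$ lies over $R_i$.*

Let $G=\operatorname{Gal}(L/K)$, and let $p$ be the characteristic exponent of the residue field. We discard initial segments of discs whenever convenient.

### Step 1. Reduction to the inertia group

Let $I\subset G$ be the inertia group of $W$. For each $\sigma\notin I$, choose $g_\sigma\in W$ with $\sigma(g_\sigma)-g_\sigma\notin\mathfrak m_W$. A late disc $S'$ contains every $g_\sigma$, so its inertia group is contained in $I$.

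By Proposition 4.2, the rings $S'\cap K\subset S'\cap L^I$ are discs. This extension is essentially étale [SGA1, V.2.2], so one ring is regular if and only if the other is. We may therefore assume $G=I$.

Now $G$ fixes $W$ and acts trivially on its residue field. The integral closure in $L$ of a disc of $V$ is local, because $G$ permutes its maximal ideals transitively and fixes the centre of $W$. So each disc of $W$ is $G$-stable and finite over the disc below it.

### Step 2. Numerical invariants

A *stage* is a pair of corresponding discs
$$R_i(\theta')\subset S_j(\theta).$$
At a given stage, write $(u,v)$ and $(x,y)$ for the parameters of $R_i$ and $S_j$, and $\kappa\subset\lambda$ for their residue fields. Define $N'$ and $N$ by requiring $u_0$ to be a unit times $u^{N'}$ in $R_i$, and a unit times $x^N$ in $S_j$. Put
$$n=[L:K],\qquad a=N/N',\qquad f=[\lambda:\kappa].$$
Let $\xi^+$ be the rank two valuation attached to $S_j(\theta)$. Then
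$$\xi^+(u)=a\,\xi^+(x),\qquad \xi^+(v)=b\,\xi^+(x)+d\,\xi^+(y)$$
for integers $b,d$. The first equation shows that $a$ is an integer. We claim that $d>0$ and
$$\theta'=\frac{b+d\theta}{a},\qquad n=adf.\tag{4}$$

The first formula compares the two boundary valuations. The function $z$ of the lower disc has boundary value zero and positive $\xi^+$-value, which gives $d>0$.

For the second formula, consider the localizations of the two discs at their boundary primes, and also their quotients by these primes. Both are finite extensions of DVRs. Applying the fundamental equality to each shows that $n/f$ is the product of the two ramification indices. That product is the index of the rank two value groups, which is $ad$.

Call a stage a *$K$-event* if $\theta'=0$, and an *$L$-event* if $\theta=0$. We must find late stages that are both.

The events form a cofinal increasing sequence. From one event up to, but excluding, the next, the indices $i,j$ are constant. So are $a$ and $f$, and hence $d$. Since $d$ is the right derivative of $\theta\mapsto\xi_\theta(v)$, the number $b$ is also constant there. Thus the affine map in (4) identifies the two half-open parameter intervals, and it matches their right endpoints.

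### Step 3. Powers of $p$

The ramification group $G_1$ of $W$ is the Sylow $p$-subgroup of $G$, and is trivial if $p=1$. For each $\sigma\notin G_1$ there is a nonzero $g\in W$ with $\sigma(g)/g\not\equiv1\pmod{\mathfrak m_W}$ [ZS, VI, §12].

At late stages, these finitely many elements $g$ are units times powers of $x$. The character
$$\chi(\sigma)=\sigma(x)/x\bmod\mathfrak m_W$$
therefore has order $m=[G:G_1]$. Since $u$ is invariant and $u/x^a$ is a unit of $W$, we have $\chi^a=1$. So $m$ divides $a$, and (4) gives
$$a/m,\quad d,\quad f\quad\text{are powers of }p.\tag{5}$$

Suppose $d=1$ at all late stages. At a $K$-event, (4) then gives $\theta=-b\in\mathbb Z\cap[0,1)$. So the stage is also an $L$-event, and we are done. This covers $p=1$.

It also covers the case where $V$ is discrete. In that case $n=e(W/V)f(W/V)$, because $L/K$ is separable. At late stages, $u$ and $x$ are uniformizers, so $a=e(W/V)$. Also $\lambda$ generates the residue field of $W$ over that of $V$, so $f\ge f(W/V)$. Thus $d=1$.

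**From now on, assume that $p>1$, that $V$ is not discrete, and that no stage is an event of both kinds.** We derive a contradiction.

At an event, exactly one of the two sequences passes to its next regular ring. Let $\tau=c/e$ be the reduced fraction used in this passage, and let $\rho$ be the degree of its residue extension. The invariants change by
$$(a,f)\mapsto(ea,\rho f)\ \text{ at an $L$-event},\qquad (a,f)\mapsto(a/e,f/\rho)\ \text{ at a $K$-event}.$$
By (5), both $e$ and $\rho$ are powers of $p$. Call the event a *jump* if $e\rho>1$. Since $V$ is not discrete, there are infinitely many jumps.

### Step 4. At a jump, the other parameter is not $p$-integral

At a $K$-event, (4) gives $\theta=-b/d$. This lies in $(0,1)$ and has a power of $p$ as denominator. So $\theta\notin\mathbb Z_{(p)}$.

Now consider a jump that is an $L$-event. Use the values of $a,b,d,x,y,\lambda$ just before it. At the event,
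$$\theta'=\frac{eb+cd}{ea}\in(0,1).$$
We show that $m$ divides $eb+cd$. By (5), this implies $\theta'\notin\mathbb Z_{(p)}$.

Each $\sigma\in G$ preserves $S_j$ and the ideal $(x)$. So $\sigma(y)=\alpha y+\beta x$, with $\alpha,\beta\in S_j$ and $\alpha$ a unit. Let $\psi\in\lambda^\times$ be the residue of $\alpha$, and write $\chi$ for $\chi(\sigma)$.

At a stage just before the event, $v/(x^by^d)$ is a unit for the $G$-invariant valuation $\xi^+$. The residue field of $\xi^+$ is $\lambda$, on which $G$ acts trivially. Moreover $\xi^+(x/y)>0$, because $\theta<1$. The invariance of $v$ therefore gives
$$\chi^b\psi^d=1.$$

We also have $\psi^e=\chi^c$. To see this, put $z=y^e/x^c$.

* If $\tau<1$, then $z$ is a unit of $W$ and $W(x)>W(y)$. Thus $1\equiv\sigma(z)/z\equiv\psi^e\chi^{-c}$ modulo $\mathfrak m_W$.
* If $\tau=1$, then $c=e=1$ and $\rho>1$. So the residue $\bar z$ is not in $\lambda$. The equality $\bar z=\sigma(\bar z)=(\psi\bar z+\bar\beta)/\chi$ forces $\psi=\chi$.

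Consequently $\chi^{eb+cd}=(\chi^b\psi^d)^e=1$ for every $\sigma$. Hence $m$ divides $eb+cd$.

### Step 5. A bounded integer that increases at every jump

Let $\kappa_0$ be the residue field of $R_0$. At each stage, put
$$\ell=\frac1{N^2[\lambda:\kappa_0]},\qquad \ell'=\frac1{nN'^2[\kappa:\kappa_0]}.$$
By (4), $\ell'/\ell=a^2f/n=a/d$. An $L$-event divides $\ell$ by $e^2\rho$ and leaves $\ell'$ unchanged. A $K$-event does the reverse.

Put $h=\operatorname{ord}_p\ell$ and $h'=\operatorname{ord}_p\ell'$. Since $a$ and $d$ divide $n$,
$$|h-h'|\le\operatorname{ord}_p n.\tag{6}$$
There are infinitely many jumps, so $h$ and $h'$ both tend to $-\infty$.

Assign to $S_j(\theta)$ the rational number $t=t_j+\ell\theta$, where $t_{j+1}$ is the value of this expression at the right endpoint $\theta=\tau$. In the same way, assign $t'=t'_i+\ell'\theta'$ to $R_i(\theta')$.

By (4), $t$ and $t'$ have equal increments between consecutive events. At each event, both equal their left limits. We can therefore choose rational initial values so that $t=t'$ at all stages.

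The groups $\ell\mathbb Z$ increase, and each increment $t_{j+1}-t_j=\ell c/e$ lies in the next one. Since $h\to-\infty$, the initial value eventually lies in $\ell\mathbb Z_{(p)}$. Hence $t_j\in\ell\mathbb Z_{(p)}$ for large $j$. The same argument applies to $t'_i$. At all late stages we get
$$\theta\equiv t/\ell,\qquad\theta'\equiv t/\ell'\pmod{\mathbb Z_{(p)}}.\tag{7}$$
These congruences also hold at the right endpoints, with the values of $\ell,\ell'$ before the event.

Consider a late jump that is an $L$-event. By Step 4 and (7),
$$\operatorname{ord}_pt<h'.$$
The jump leaves $h'$ unchanged and replaces $h$ by
$$h_1=h-2\operatorname{ord}_pe-\operatorname{ord}_p\rho<h.$$
If $h\le h'$, then $|h_1-h'|>|h-h'|$.

If $h>h'$, apply (7) at $\theta=c/e$. It gives
$$\operatorname{ord}_pe=h-\operatorname{ord}_pt\ge h-h'+1.$$
Thus $h'-h_1\ge h-h'+2$, and again $|h_1-h'|>|h-h'|$.

The same argument, with the two sides exchanged, applies to a jump that is a $K$-event. So the integer $|h-h'|$ increases strictly at every late jump, and is unchanged otherwise. This contradicts (6), and proves Theorem 5.1. ∎

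## 6. Proofs of Theorems B and C

We first treat valuations of rational rank two, by the usual monomial argument (compare [CP, Pi]).

**Lemma 6.1.** *Let $R$ be a two-dimensional excellent regular local ring. Let $V$ be the union of a quadratic sequence starting at $R$, and suppose $V$ has rational rank two. Let $W$ extend $V$ to a finite extension $L/K$, and let $0\ne g\in R$. Every late ring $R'$ of the sequence has regular parameters $u',v'$ such that:*

1. *$g$ is a unit times a monomial in $u',v'$;*
2. *the ring $T$ lying over $R'$ at the centre of $W$ is toroidal for $u'v'=0$;*
3. *if $T$ is unramified over the generic point of $v'=0$, then $T$ is also toroidal for $u'=0$, and likewise with $u',v'$ exchanged.*

*Proof.* Apply (F2) to the product of $g$ with two elements whose values are rationally independent. We may then assume that $g$ is a unit times a monomial in parameters $u,v$ of $R$ with independent values. Every later ring $R'$ has parameters $u',v'$ that form a basis for the Laurent monomials in $u,v$. This gives (1).

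By (F2), there is a regular local ring $S$ of $L$, essentially of finite type over $R$ and dominated by $W$, in which $u,v$ are units times monomials in parameters $x,y$. Let $M\cong\mathbb Z^2$ be the group of Laurent monomials in $x,y$. For a Laurent monomial $w$ in $u,v$, write $[w]\in M$ for its monomial part. These elements form a subgroup of finite index in $M$.

Let $Q\subset M$ be the saturation in $M$ of the monoid generated by $[u']$ and $[v']$. Some positive power of $x$ equals $[w]$ with $w\in V$. For late $R'$ we have $w\in R'$, so $x\in Q$. Likewise $y\in Q$.

By (F3), the localization of $S[Q]$ at the centre of $W$ is toroidal with chart $Q$. Its maximal ideal is generated by $Q\setminus\{1\}$. It contains $R'$, and $u',v'$ generate an ideal primary to its maximal ideal. By (F4), it is $T$. This proves (2).

The order of vanishing along $v'=0$ in $T$ restricts to a surjection $M\to\mathbb Z$ that kills $[u']$. Under the hypothesis of (3), it sends $[v']$ to $1$. So $Q$ is freely generated by $[v']$ and the primitive element $x'$ on the ray of $[u']$. Then $T$ is regular with parameters $x',v'$, and $u'$ is a unit times a power of $x'$. This proves (3). ∎

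**Proof of Theorems B and C.** Call a point of $X$ *bad* if the desired conclusion fails at some point of $Y$ over it.

By excellence, $Y\to X$ is finite, and the normal surface $Y$ has finitely many singular points. In Theorem B, the reduced inverse image of $D$ also has finitely many singular points. So there are finitely many bad points, all of codimension two. In Theorem B they lie on $D$.

Blow up all bad points, normalize again in $L$, and repeat. In Theorem B, replace $D$ each time by its reduced inverse image, which remains snc. Every new bad point lies over an old one.

Suppose the process does not stop. By König's lemma, there is an infinite quadratic sequence consisting entirely of local rings of bad points. Let $V$ be its union. It has finitely many extensions $W$ to $L$. Their centres are all the points over any given ring of the sequence.

*Suppose $V$ has rational rank two.* Apply Lemma 6.1 to each $W$. For Theorem C, part (2) shows that late rings of the sequence are not bad.

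For Theorem B, take $g$ to be an equation of $D$. In a late ring, $D$ consists of one or both coordinate axes. If it consists of both, use (2). If it consists of one, the cover is unramified along the other, so (3) applies. Either way we have a contradiction.

*Suppose $V$ has rational rank one.* The rings $R_i$ of §4 belong to the sequence. By Proposition 4.2, for large $i$ every ring lying over $R_i$ is a disc of some $W$, and hence is toric. This contradiction proves Theorem C.

For Theorem B, the divisor $D$ is given by $u_i=0$ for all large $i$. By Theorem 5.1, for one such $i$ the ring lying over $R_i$ at $W$ is some $S_j$. This ring is regular, and the reduced inverse image of $D$ is the regular curve $x_j=0$. All other points over $R_i$ are Galois conjugate to this one. So $R_i$ is not bad, a contradiction. ∎
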